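\documentclass[12pt]{amsproc}

\usepackage{amsmath, amsthm, amssymb, hyperref}
\usepackage[margin=1.3in]{geometry}

\def\FF{{\mathbb F}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\ZZ{{\mathbb Z}}
\def\hhat{{\hat h}}
\def\Kbar{{\bar K}}
\def\Gal{\mathrm{Gal}}
\def\ord{\mathrm{ord}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\title[Free subgroups of arboreal Galois groups]{Free subgroups of arboreal Galois groups \\ associated to non-PCF rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a rational map over a number field which is not postcritically finite. We prove that there is a prime $\ell$ such that the arboreal Galois group of $f$ at every non-exceptional base point contains a non-abelian free pro-$\ell$ group. In particular this Galois group satisfies no group law, and it has every finite $\ell$-group as a subquotient. We also prove lower bounds of the form $\exp\exp(\kappa\sqrt n)$ for the degrees of the fields generated by the $n$-th preimages of a wandering critical point, and by the preperiodic points with orbits of size at most $n$. No irreducibility hypothesis and no Diophantine conjecture is assumed.
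\end{abstract}

\maketitle

\section{Introduction}\label{IntroSect}

Let $K$ be a number field and let $f(x)\in K(x)$ have degree $d\geq2$. Write $f^n$ for the $n$-th iterate of $f$. A point of $\PP^1(\Kbar)$ is {\em wandering} if its forward orbit is infinite, and {\em exceptional} if its backward orbit is finite. The map $f$ is {\em postcritically finite}, or {\em PCF}, if it has no wandering critical point.

Given a non-exceptional point $\alpha\in\PP^1(K)$, put
\[
K_n=K(f^{-n}(\alpha)),\qquad K_\infty=\bigcup_{n\geq0}K_n,\qquad G=\Gal(K_\infty/K).
\]
The group $G$ acts faithfully on the tree of iterated preimages of $\alpha$, and it is called the arboreal Galois group of $(f,\alpha)$. Since the work of Odoni \cite{Odoni} and Stoll \cite{Stoll}, the guiding expectation has been that $G$ is very large unless there is a dynamical reason for it to be small; see the survey \cite{JonesSurvey}. For general non-PCF maps over number fields, the available finite index theorems, such as \cite{BridyTucker} and \cite{JKLMTW}, are in low degree and are conditional. They assume the $abc$ conjecture or Vojta's conjecture. They also assume {\em eventual stability} \cite{JonesLevy}, meaning that the number of Galois orbits in $f^{-n}(\alpha)$ is bounded.

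One can ask instead how small $G$ can be. Andrews-Petsche \cite{AP} conjectured that, for polynomials, $G$ is abelian only in examples coming from power maps and Chebyshev polynomials. Ferraguti-Ostafe-Zannier \cite{FOZ} treated non-PCF maps, and Leung-Petsche \cite{LP} treated PCF maps with a wandering base point. The conjecture has now been proved by Ji-Song-Xie \cite{JSX} and by Ferraguti-Pagano \cite{FP26}.

There remains a wide gap between being non-abelian and being large. For non-PCF maps, the following unconditional results are known.
\begin{itemize}
\item[(a)] Infinitely many primes ramify in $K_\infty$, by a theorem of Bridy et al.\ \cite{Bridy+}, and $G$ is not abelian \cite{FOZ}.
\item[(b)] If $f$ is a quadratic polynomial, then $G$ is not topologically finitely generated, by a theorem of Ferraguti-Pagano \cite{FP20}. Under irreducibility hypotheses, Jones \cite{JonesDensity} showed for monic integer quadratics that $K_{n+1}/K_n$ is infinitely often as large as possible.
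\item[(c)] If $f$ is a unicritical polynomial, then $[K_n:K]$ grows at least exponentially, by a theorem of Pagano \cite{Pagano}. The expected growth is doubly exponential.
\end{itemize}

Our main result is a large image theorem which applies to every non-PCF map and every non-exceptional base point. Let $\pi(f)$ be the set of primes which divide the ramification index of some wandering critical point of $f$. This set is nonempty exactly when $f$ is not PCF. By a {\em subquotient} of a profinite group we mean a continuous quotient of a closed subgroup.

\begin{thm}\label{MainThm}
Let $K$ be a number field, let $f(x)\in K(x)$ be a non-PCF rational map of degree $d\geq2$, and let $\alpha\in\PP^1(K)$ be non-exceptional.
\begin{itemize}
\item[(i)] Every countably based prosolvable group whose order involves only primes in $\pi(f)$ is a subquotient of $G$.
\item[(ii)] For each $\ell\in\pi(f)$, the group $G$ has a closed subgroup isomorphic to the free pro-$\ell$ group on two generators. In particular $G$ contains a non-abelian free group, and it satisfies no nontrivial group law.
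\end{itemize}
\end{thm}

When $d=2$ the group $G$ is a pro-$2$ group, so part (i) is best possible. The finite subquotients of the arboreal Galois group of a non-PCF quadratic rational map are exactly the finite $2$-groups.

The proof studies the position in the tree at which inertia acts. Faltings' theorem, used as in \cite{Bridy+}, shows that below any given vertex infinitely many primes have nontrivial inertia. On the other hand, inertia at a large prime acts only below a bounded number of deep vertices, because a critical orbit modulo that prime can enter the tree in very few ways. We cannot say where these vertices are, nor can we exclude coincidences between different critical orbits. A Baire category argument nevertheless finds a subtree in which one can isolate them one at a time. There, inertia elements at different primes can be nested so as to generate an infinite iterated wreath product. Since the argument never moves one vertex to another by the Galois action, it needs no form of stability.

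Inertia elements have also been used to constrain arboreal Galois groups of non-PCF maps by K\"onig \cite{Koenig}. The principle that elements of arbitrarily small support rule out group laws is due to Ab\'ert \cite{Abert}.

The hypothesis that $f$ is not PCF cannot simply be dropped, since $G$ is metabelian for $f(x)=x^d$. It enters the proof when Faltings' theorem is applied to a critical orbit.

Our second result is quantitative. Write $e(c)$ for the ramification index of $f$ at a point $c$.

\begin{thm}\label{GrowthThm}
Let $K$ be a number field, and let $f(x)\in K(x)$ be a rational map of degree $d\geq2$ with a wandering critical point $c$.
\begin{itemize}
\item[(i)] If $\alpha\in\PP^1(K)$ lies in the forward orbit or the backward orbit of $c$, then
\[
\liminf_{n\to\infty}\frac{\log\log[K_n:K]}{\sqrt n}\geq\sqrt{\log d\cdot\log e(c)}.
\]
\item[(ii)] Let $L_n$ be generated over $K$ by all points whose forward orbit has at most $n$ elements. There is a constant $\kappa>0$, depending only on $d$, such that $[L_n:K]\geq\exp\exp(\kappa\sqrt n)$ for all large $n$.
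\end{itemize}
\end{thm}

The fields $L_n$ are the dynamical analogues of the torsion fields of an elliptic curve. For power, Chebyshev and Latt\`es maps, each point generating $L_n$ comes from a torsion point of an algebraic group. The proof of Theorem \ref{GrowthThm} uses places at which $c$ has periodic reduction. Leung-Petsche \cite{LP} use places of periodic reduction at which the cycle is indifferent, in order to obtain preimages in a fixed local field. Here the cycle is attracting, and this forces ramification.

These theorems fall short of the expected finite index statements. They say nothing about PCF maps, and the bounds in Theorem \ref{GrowthThm} have $\sqrt n$ where one expects $n$. We also obtain no comparable degree bound for an arbitrary base point.

\section{Inertia at places of good reduction}\label{LocalSect}

From now on we assume that the critical points of $f$ are $K$-rational; we justify this at the start of $\S$\ref{RamSect}. There are at most $2d-2$ of them, and $\sum_c(e(c)-1)=2d-2$.

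Call a non-Archimedean place $v$ of $K$ {\em good} if $f$ has good reduction at $v$, the residue field $\FF_v$ has characteristic $>d$, and the critical points of $f$ have distinct reductions. All but finitely many places are good. At a good place the reduced map $\bar f$ is separable and tamely ramified, so its ramification divisor is the reduction of that of $f$. Hence the critical points of $\bar f$ are the points $\bar c$, with the same indices $e(c)$. Define the finite set
\[
P_v=\{\bar f^j(\bar c)\mid c\text{ a critical point of }f,\ j\geq0\}\subseteq\PP^1(\FF_v).
\]

Let $w$ be a place of $\Kbar$ above $v$. We write $x\mapsto\bar x$ for reduction at $w$, and $I_w\subseteq\Gal(\Kbar/K)$ for the inertia group. Thus $x$ and $\tau(x)$ have the same reduction for $\tau\in I_w$. Normalize the valuation by $\ord_w(K^\times)=\ZZ$. For points $x=(x_1:x_2)$ and $y=(y_1:y_2)$, each written with $w$-integral coordinates at least one of which is a unit, put
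\[
\lambda_w(x,y)=\ord_w(x_1y_2-x_2y_1)\in\QQ_{\geq0}\cup\{\infty\}.
\]
This is positive if and only if $\bar x=\bar y$. Let $n_w(x)$ be the size of the $I_w$-orbit of $x$, which is the ramification index of $K(x)/K$ at $w$. Then
\begin{equation}\label{Denominator}
n_w(x)\lambda_w(x,z)\in\ZZ\qquad\text{if $z\neq x$ and $z$ is fixed by $I_w$.}
\end{equation}

\begin{lem}\label{LocalLemma}
Let $w$ lie above a good place $v$, and let $y,z\in\PP^1(\Kbar)$.
\begin{itemize}
\item[{\bf (a)}] For $k\geq1$, the fiber $f^{-k}(y)$ reduces to $\bar f^{-k}(\bar y)$, and
\[
\lambda_w(f^k(z),y)=\sum_{x\in f^{-k}(y)}\lambda_w(z,x).
\]
In both statements fibers are counted with multiplicity.
\item[{\bf (b)}] If $c$ is a critical point and $\bar z=\bar c$, then $\lambda_w(f(z),f(c))=e(c)\lambda_w(z,c)$.
\item[{\bf (c)}] Let $\tau\in I_w$ fix $y$. Then $\tau$ fixes each $x\in f^{-1}(y)$ for which $\bar x$ is not critical. If $\bar y\notin P_v$, then $\tau$ fixes every point of the backward orbit of $y$.
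\item[{\bf (d)}] Let $x\in f^{-k}(y)$, and suppose that no critical point occurs twice among $\bar x,\bar f(\bar x),\dots,\bar f^{k-1}(\bar x)$. Then the orbit of $x$ under the stabilizer of $y$ in $I_w$ has at most $2^{2d-2}$ elements.
\item[{\bf (e)}] If $I_w$ fixes $y$, then it acts on the backward orbit of $y$ through a quotient of its procyclic tame quotient. The order of this quotient involves only primes $\leq d$.
\end{itemize}
\end{lem}

\begin{proof}
{\bf (a)} Write $f^k=(F_1:F_2)$ with $v$-integral forms whose resultant is a unit. The form $y_2F_1-y_1F_2$ has nonzero reduction. By Gauss's lemma it equals a unit times
\[
\prod_{x\in f^{-k}(y)}(x_2X_1-x_1X_2).
\]
Reducing this identity gives the first statement. Evaluating it at $z$ gives the second, since one of $F_1(z_1,z_2)$ and $F_2(z_1,z_2)$ is a unit.

{\bf (b)} The points of $f^{-1}(f(c))$ which reduce to $\bar c$ have total multiplicity $e(c)$, so $c$ is the only one. Now apply {\bf (a)}.

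{\bf (c)} If $\bar x$ is not critical, then $x$ is the only point of $f^{-1}(y)$ with reduction $\bar x$, so $\tau(x)=x$. If $\bar y\notin P_v$, then no point of the backward orbit of $\bar y$ is critical, and the second statement follows by induction.

{\bf (d)} The orbit consists of points of $f^{-k}(y)$ with reduction $\bar x$. Their number is at most the ramification index of $\bar f^k$ at $\bar x$. By hypothesis this index is at most $\prod_ce(c)\leq\prod_c2^{e(c)-1}=2^{2d-2}$.

{\bf (e)} The group $I_w$ acts on the rooted tree with levels $f^{-k}(y)$, in which each vertex has at most $d$ children. So its image at any finite level has order divisible only by primes $\leq d$. The residue characteristic exceeds $d$, so wild inertia acts trivially.
\end{proof}

The next lemma shows that a critical point with periodic reduction forces ramification. For the attracting fixed point, compare \cite{LP}.

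\begin{lem}\label{AttractingLemma}
Let $w$ lie above a good place, and let $c$ be a critical point with $\bar f^r(\bar c)=\bar c$ for some $r\geq1$.
\begin{itemize}
\item[{\bf (a)}] Each point of the cycle of $\bar c$ is the reduction of exactly one fixed point of $f^r$. That fixed point has multiplicity one and is fixed by $I_w$.
\item[{\bf (b)}] Let $\xi$ be the fixed point of $f^r$ reducing to $\bar c$, and let $y\neq\xi$ satisfy $\bar y=\bar c$. For every $j\geq0$ there exists $y_j\in f^{-rj}(y)$ with
\[
n_w(y_j)\geq e(c)^j/\lambda_w(y,\xi).
\]
\end{itemize}
\end{lem}

\begin{proof}
{\bf (a)} Write $f^r=(F_1:F_2)$ as before. The form $X_2F_1-X_1F_2$ has nonzero reduction, so the fixed points of $f^r$ reduce to those of $\bar f^r$, with multiplicity. At each point of the cycle of $\bar c$, the multiplier of $\bar f^r$ is $0$, so the fixed point is simple. Its unique lift must be fixed by $I_w$.

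{\bf (b)} Put $y_0=y$. Suppose that $0<\lambda_w(y_j,\xi)<\infty$. Lemma \ref{LocalLemma} {\bf (a)} gives
\[
\lambda_w(\xi,y_j)=\sum_{x\in f^{-r}(y_j)}\lambda_w(\xi,x).
\]
At least $e(c)$ of the terms are positive, since the ramification index of $\bar f^r$ at $\bar c$ is at least $e(c)$. So some $y_{j+1}\in f^{-r}(y_j)$ satisfies
\[
0<\lambda_w(y_{j+1},\xi)\leq\lambda_w(y_j,\xi)/e(c).
\]
The result follows from (\ref{Denominator}).
\end{proof}

Evaluating the form $X_2F_1-X_1F_2$ at a point $z$ also gives, at any good place and for any $r\geq1$,
\begin{equation}\label{FixedPointSum}
\lambda_w(f^r(z),z)=\sum_{f^r(\xi)=\xi}\lambda_w(z,\xi),
\end{equation}
where fixed points are counted with multiplicity.

\section{A result on the location of ramification}\label{RamSect}

Call $\alpha\in\PP^1(K)$ {\em admissible} if it is not periodic and its backward orbit contains no critical point.

It suffices to prove Theorems \ref{MainThm} and \ref{GrowthThm} (i) for admissible base points, and we are free to enlarge $K$. Indeed, the backward orbit of a non-exceptional $\alpha$ is an infinite set of bounded height. By Northcott's theorem, only finitely many of its points lie in the forward orbit of $\alpha$ or of a critical point. Any other point $\alpha'\in f^{-s}(\alpha)$ is admissible over any finite extension $K'/K$ over which $\alpha'$ and the critical points are defined. The arboreal Galois group of $(f,\alpha')$ over $K'$ is a subquotient of $G$, and
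\[
[K'(f^{-n}(\alpha')):K']\leq[K_{n+s}:K].
\]
This gives the reduction for Theorem \ref{MainThm} (i), from which we will deduce part (ii) by pure group theory. For Theorem \ref{GrowthThm} (i) we choose $\alpha'$ in the backward orbits of both $\alpha$ and $c$; one of these contains the other, and both are infinite. For Theorem \ref{GrowthThm} (ii) we use $[K'L_n:K']\leq[L_n:K]$.

Let $\alpha$ be admissible. The sets $T_n=f^{-n}(\alpha)$ are pairwise disjoint, and they are the levels of a regular $d$-ary rooted tree $T$. We say that a vertex $x$ is {\em below} $y$ if $x$ is in the backward orbit of $y$. Let $\partial T$ be the compact space of ends $\omega=(\omega_0,\omega_1,\dots)$, where $\omega_n\in T_n$ and $f(\omega_{n+1})=\omega_n$. For a vertex $y$, let $C(y)\subseteq\partial T$ be the set of ends through $y$.

Fix $\ell\in\pi(f)$. If $w$ lies above a good place, the image of $I_w$ in $G$ is procyclic by Lemma \ref{LocalLemma} {\bf (e)}. Let $J_w$ be its Sylow pro-$\ell$ subgroup, and let $\Sigma_w\subseteq\partial T$ be the set of ends moved by $J_w$.

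\begin{thm}\label{RamThm}
Let $\alpha$ be admissible and let $\ell\in\pi(f)$.
\begin{itemize}
\item[{\bf (a)}] For each vertex $y$, infinitely many good places $v$ have an extension $w$ such that $\Sigma_w$ meets $C(y)$.
\item[{\bf (b)}] Let $m\geq1$. For all but finitely many good places $v$, and all $w$ above $v$, the vertices of levels $\leq m$ have distinct reductions and are fixed by $I_w$, and $\Sigma_w$ meets $C(y)$ for at most $4d-4$ vertices $y\in T_m$.
\end{itemize}
\end{thm}

Part {\bf (a)} adapts the proof of infinite ramification in \cite{Bridy+}.

\begin{proof}
{\bf (a)} Choose a wandering critical point $c$ with $\ell\mid e(c)$, and put $b=f(c)$. No point of the forward orbit of $c$ is a vertex of $T$. Suppose the assertion fails. Then there is a finite set $S$ of places, containing all those which are not good, such that $J_w$ fixes every vertex $x$ below $y$ whenever $w$ lies above a place outside $S$. For such $w$ and $x$ we have $\ell\nmid n_w(x)$.

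We claim that $\lambda_w(x,b)\in\ell\ZZ_{(\ell)}$. If $\bar x\neq\bar b$, then $\lambda_w(x,b)=0$. Otherwise $x$ has a preimage $x'$ reducing to $\bar c$. By Lemma \ref{LocalLemma} {\bf (b)} we have $\lambda_w(x,b)=e(c)\lambda_w(x',c)$, and $\lambda_w(x',c)\in\ZZ_{(\ell)}$ by (\ref{Denominator}). This proves the claim. Lemma \ref{LocalLemma} {\bf (a)} now gives
\begin{equation}\label{Divisible}
\lambda_w(f^k(b),u)\in\ell\ZZ_{(\ell)}\qquad\text{for all $k\geq0$ and all $u$ below $y$.}
\end{equation}

Choose distinct vertices $u_0,\dots,u_5$ below $y$, and let $L=K(u_0,\dots,u_5)$. Take $\varphi\in L(x)$ with divisor $(u_1)+\dots+(u_5)-5(u_0)$. Enlarge $S$ so that, outside $S$, the extension $L/K$ is unramified and
\[
\ord_w\varphi(z)=\sum_{i=1}^5\lambda_w(z,u_i)-5\lambda_w(z,u_0).
\]
By (\ref{Divisible}), each $\varphi(f^k(b))\in L^\times$ has valuation divisible by $\ell$ at every prime of $L$ not above $S$. Such elements fall into finitely many classes modulo $\ell$-th powers, by the finiteness of the class group and the unit theorem. Since $b$ is wandering, there is therefore some $a\in L^\times$ for which the curve
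\[
aY^\ell=\varphi(X)
\]
has infinitely many $L$-rational points. This curve is a cyclic cover of $\PP^1$ of degree $\ell$, with six branch points if $\ell\neq5$ and five if $\ell=5$. Its genus is at least $2$, which contradicts Faltings' theorem \cite{Faltings}.

{\bf (b)} The vertices of levels $\leq m$ form a finite Galois-stable set. For all but finitely many $v$ they have distinct reductions at every $w$ above $v$, and then $I_w$ fixes each of them. If $y\in T_m$ and $\Sigma_w$ meets $C(y)$, then $\bar y\in P_v$ by Lemma \ref{LocalLemma} {\bf (c)}. So it is enough to show that the forward orbit of each critical point $\bar c$ contains at most two points of $\bar f^{-m}(\bar\alpha)$.

Let $j_0$ be the least index $j$ with $\bar f^j(\bar c)\in\bar f^{-m}(\bar\alpha)$, and let $j>j_0$ be another such index. Then $\bar f^{j-j_0}(\bar\alpha)=\bar\alpha$. If $j-j_0\leq m$, then $\bar f^j(\bar c)$ is the reduction both of a vertex of level $m$ and of a vertex of level $m-(j-j_0)$, which is impossible. Hence $j>j_0+m$, so $\bar f^j(\bar c)$ belongs to the cycle of $\bar\alpha$. Only one point of this cycle is mapped to $\bar\alpha$ by $\bar f^m$. Thus all such $j$ give the same point.
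\end{proof}

\section{The proof of Theorem \ref{MainThm}}

We continue to assume that $\alpha$ is admissible. Say that a vertex $u$ is {\em $\ell$-isolating} if, for every vertex $x$ below $u$, infinitely many good places have an extension $w$ with
\begin{equation}\label{Isolating}
\emptyset\neq\Sigma_w\cap C(u)\subseteq C(x).
\end{equation}
Every vertex below an $\ell$-isolating vertex is again $\ell$-isolating. The following proposition is the main step of the proof.

\begin{prop}\label{BaireProp}
Let $\ell\in\pi(f)$. Below every vertex of $T$ there is an $\ell$-isolating vertex.
\end{prop}

\begin{proof}
For $m\geq0$, let $E_m$ be the set of ends $\omega$ with the following property: for every $n\geq m$, infinitely many good places have an extension $w$ with
\[
\emptyset\neq\Sigma_w\cap C(\omega_m)\subseteq C(\omega_n).
\]
For fixed $n$ this condition depends only on $\omega_n$. Hence $E_m$ is closed.

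\medskip

{\bf Step 1:} We show that the sets $E_m$ cover $\partial T$. Let $\omega$ be an end. By Theorem \ref{RamThm} {\bf (a)}, we can choose places $w_1,w_2,\dots$, lying above distinct good places of $K$, such that $\Sigma_{w_i}$ meets $C(\omega_i)$. Put
\[
A_j=C(\omega_j)\setminus C(\omega_{j+1}).
\]
Pass to a subsequence by a diagonal argument, so that for each $j$ one of the following holds: $\Sigma_{w_i}$ meets $A_j$ for all large $i$, or $\Sigma_{w_i}$ misses $A_j$ for all large $i$.

The first alternative holds for at most $4d-4$ values of $j$. Otherwise, take $4d-3$ such values and a level $m'$ larger than all of them. The corresponding sets $A_j$ are disjoint, and each is a union of sets $C(y)$ with $y\in T_{m'}$. So for all large $i$, the set $\Sigma_{w_i}$ would meet at least $4d-3$ of the latter, contrary to Theorem \ref{RamThm} {\bf (b)}.

Choose $m$ larger than every $j$ of the first kind. Given $n\geq m$, for all large $i$ the set $\Sigma_{w_i}$ meets $C(\omega_n)$ and misses $A_m\cup\dots\cup A_{n-1}$. Thus $\omega\in E_m$.

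\medskip

{\bf Step 2:} Let $y$ be a vertex. By the Baire category theorem, some $E_m$ has nonempty interior in $C(y)$. So $C(u)\subseteq E_m$ for some vertex $u$ below $y$, which we may take to have level at least $m$. Given $x$ below $u$, apply the definition of $E_m$ to an end through $x$, with $n$ the level of $x$. This gives (\ref{Isolating}).
\end{proof}

The group $J_w$ may be infinite. The next lemma finds a part of the tree on which one of its elements has order exactly $\ell$.

\begin{lem}\label{OrderLemma}
Let $u$ be $\ell$-isolating and let $x$ be a vertex below $u$. There exist $g\in G$ and a vertex $x'$ below $x$ such that
\begin{itemize}
\item[{\bf (A)}] $g$ fixes $x$, and fixes every end in $C(u)\setminus C(x)$;
\item[{\bf (B)}] the vertices $x',gx',\dots,g^{\ell-1}x'$ are distinct;
\item[{\bf (C)}] $g^\ell$ fixes every vertex below $x'$.
\end{itemize}
\end{lem}

\begin{proof}
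Choose $w$, above a good place $v$, satisfying (\ref{Isolating}). By Theorem \ref{RamThm} {\bf (b)} we may assume that $I_w$ fixes $x$, and that $\bar\alpha$ has $d$ distinct preimages under $\bar f$. Let $\tau$ be a topological generator of $J_w$. It moves some vertex $y$ below $x$.

The backward orbit $E$ of $\bar y$ under $\bar f$ is infinite. Indeed, suppose it is finite. Since $\bar f^{-1}(E)\subseteq E$ and $\bar f$ is surjective on $\PP^1(\overline{\FF}_v)$, the map $\bar f$ permutes $E$ and each point of $E$ has only one preimage. Then $\bar\alpha\in E$, contrary to the choice of $w$.

Since $P_v$ is finite, Lemma \ref{LocalLemma} {\bf (a)} provides a vertex $x'$ below $y$ whose reduction is outside $P_v$. As $\tau$ moves $y$, the $J_w$-orbit of $x'$ has size $\ell^s$ for some $s\geq1$. Put $g=\tau^{\ell^{s-1}}$. Then {\bf (A)} and {\bf (B)} hold. Finally $g^\ell$ is the image of an element of $I_w$ which fixes $x'$, so {\bf (C)} follows from Lemma \ref{LocalLemma} {\bf (c)}.
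\end{proof}

For a sequence of primes $\ell_1,\ell_2,\dots$, the iterated wreath product $W(\ell_1,\ell_2,\dots)$ is the profinite group of all permutations of $\prod_j\ZZ/\ell_j\ZZ$ of the form
\[
(a_j)_{j\geq1}\longmapsto\big(a_j+\phi_j(a_1,\dots,a_{j-1})\big)_{j\geq1},
\]
where the $\phi_j$ are arbitrary functions. Let $s_j$ be the element which adds $1$ to $a_j$ if $a_1=\dots=a_{j-1}=0$, and changes nothing else. The $s_j$ generate this group topologically. Indeed, by induction $s_1,\dots,s_{j-1}$ generate a group which is transitive on the first $j-1$ coordinates, so the conjugates of $s_j$ yield every $\phi_j$.

\begin{proof}[Proof of Theorem \ref{MainThm}]
(i) Applying Proposition \ref{BaireProp} once for each prime in the finite set $\pi(f)$, we find a vertex $u$ which is $\ell$-isolating for all $\ell\in\pi(f)$. Choose a sequence $\ell_1,\ell_2,\dots$ in $\pi(f)$ in which each of these primes occurs infinitely often, and put $W=W(\ell_1,\ell_2,\dots)$. We first show that $W$ is a subquotient of $G$.

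Set $x_0=u$. For $j\geq1$, apply Lemma \ref{OrderLemma} to the prime $\ell_j$ and the vertex $x_{j-1}$, obtaining $g_j\in G$ and a vertex $x_j$ below $x_{j-1}$. For $0\leq a_j<\ell_j$ define
\[
[a_1,\dots,a_k]=g_1^{a_1}g_2^{a_2}\cdots g_k^{a_k}x_k.
\]
By {\bf (A)}, the vertex $g_{j+1}^{a_{j+1}}\cdots g_k^{a_k}x_k$ lies below $x_j$. Considering the first index at which two tuples differ, we see from {\bf (B)} that the vertices $[a_1,\dots,a_k]$ are distinct.

We compute the action of $g_j$ on them. Suppose that $a_i\neq0$ for some $i<j$, and take $i$ minimal. Then $[a_1,\dots,a_k]$ lies below $g_i^{a_i}x_i$. The set $C(g_i^{a_i}x_i)$ is contained in $C(u)$ and is disjoint from $C(x_i)\supseteq C(x_{j-1})$. So $g_j$ fixes $[a_1,\dots,a_k]$, by {\bf (A)}. Suppose instead that $a_i=0$ for all $i<j$. If $j>k$, the vertex is $x_k$, which $g_j$ fixes because it fixes $x_{j-1}$. If $j\leq k$, then $g_j$ replaces $a_j$ by $a_j+1$ modulo $\ell_j$, by {\bf (C)}.

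Thus $g_j$ acts as $s_j$ for every $k$. It follows that the closed subgroup of $G$ generated by the $g_j$ maps continuously onto $W$.

It remains to embed in $W$ an arbitrary group $Q$ as in the statement. This is the Kaloujnine-Krasner argument. There is a chain of open subgroups $Q=Q_0\supset Q_1\supset\cdots$, possibly finite, with trivial intersection, in which $Q_j$ is normal in $Q_{j-1}$ of prime index $p_j\in\pi(f)$. Choose $t_j\in Q_{j-1}\setminus Q_j$. The left cosets of $Q_k$ are $t_1^{a_1}\cdots t_k^{a_k}Q_k$ with $0\leq a_j<p_j$. Each element of $Q_{k-1}$ acts on $Q_{k-1}/Q_k$ by a translation. Hence the action of $Q$ on these cosets embeds it as a closed subgroup of $W(p_1,p_2,\dots)$. Finally $(p_j)$ is a subsequence of $(\ell_j)$, so $W(p_1,p_2,\dots)$ embeds in $W$ by acting on the corresponding coordinates.

(ii) Let $F$ be the free pro-$\ell$ group on two generators. By (i), some closed subgroup of $G$ maps onto $F$, and so does a Sylow pro-$\ell$ subgroup $H$ of it. Lift the two generators to $H$. By freeness, the lifts define a continuous homomorphism $F\to H$ which splits $H\to F$, and is therefore injective. The abstract free group on two generators is residually a finite $\ell$-group, so it embeds in $F$.
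\end{proof}

\section{Growth of degrees}

We now prove Theorem \ref{GrowthThm}. Fix the wandering critical point $c$ and put $e=e(c)$. Let $S$ be the finite set of places of $K$ which are Archimedean, or not good, or satisfy $\bar f(\bar c)=\bar c$. Constants implied by $O(\cdot)$, $\ll$ and $\gg$ depend only on $K$, $f$ and $\alpha$.

Let $h$ be the absolute logarithmic Weil height. It is bounded on the preperiodic points of $f$ and on any backward orbit. For distinct points $x,y\in\PP^1(L)$, where $L/K$ is finite, and for a place $\nu$ of $L$, put
\[
\delta_\nu(x,y)=\frac{|x_1y_2-x_2y_1|_\nu}{\max(|x_1|_\nu,|x_2|_\nu)\max(|y_1|_\nu,|y_2|_\nu)},
\]
and define
\[
h^S(x,y)=-\sum_{\nu\text{ not above }S}\frac{[L_\nu:\QQ_\nu]}{[L:\QQ]}\log\delta_\nu(x,y).
\]
This does not depend on $L$. By the product formula, the same sum over all places equals $h(x)+h(y)$. Since $\delta_\nu\leq1$ at finite places and $\delta_\nu\leq2$ at infinite places, we obtain
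\begin{equation}\label{HeightBound}
h^S(x,y)\leq h(x)+h(y)+\log2.
\end{equation}
Keeping a single term of the sum gives, for $w$ not above $S$,
\begin{equation}\label{Liouville}
\lambda_w(x,y)\ll[K(x,y):K]\,(h(x)+h(y)+1).
\end{equation}

We use the following theorem of Silverman (\cite{Silverman}, Theorem E). If $z\in\PP^1(K)$ is wandering and $\beta\in\PP^1(K)$ is not exceptional, then $d^{-k}\log\delta_v(f^k(z),\beta)\to0$ at every place $v$. Now $h(f^k(c))=d^k\hhat_f(c)+O(1)$, where the canonical height $\hhat_f(c)$ is positive. Therefore, for $\beta=\alpha$ and for $\beta=c$,
\begin{equation}\label{SilvermanBound}
h^S(f^k(c),\beta)\gg d^k\qquad\text{for all large $k$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{GrowthThm} (i)]
As explained in $\S$\ref{RamSect}, we may assume that $\alpha$ is admissible and that $f^a(\alpha)=c$ for some $a\geq1$. Let $r$ be a large prime and put $k=r-a$. Let $X$ be the set of $x\in T_k$ which have the same reduction as $c$ at some place $w$ not above $S$. By Lemma \ref{LocalLemma} {\bf (a)},
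\[
h^S(f^k(c),\alpha)=\sum_{x\in X}h^S(c,x).
\]
Each term on the right is $O(1)$ by (\ref{HeightBound}). Hence $|X|\gg d^r$ by (\ref{SilvermanBound}).

Fix $x\in X$ and a corresponding place $w$, above $v$. Then $\bar f^r(\bar c)=\bar c$. Since $r$ is prime and $v\notin S$, the exact period of $\bar c$ is $r$. Let $\alpha=x_0,x_1,\dots,x_k=x$ be the path from the root to $x$. As $k<r$, the reductions $\bar x_i$ are distinct points of the cycle of $\bar c$.

\medskip

{\bf Step 1:} We find $\tau_x\in I_w$ which fixes $x$ and moves a vertex below $x$ of controlled level. Let $\xi$ be the fixed point of $f^r$ reducing to $\bar c$. By Lemma \ref{LocalLemma} {\bf (a)}, (\ref{FixedPointSum}) and (\ref{Liouville}),
\[
\lambda_w(x,\xi)\leq\lambda_w(f^r(x),\xi)=\lambda_w(c,\xi)\leq\lambda_w(f^r(c),c)\ll d^r.
\]
Lemma \ref{AttractingLemma} {\bf (b)} gives vertices $y_j$ below $x$, of level $k+rj$, with $n_w(y_j)\gg e^jd^{-r}$. On the other hand $n_w(x)\leq2^{2d-2}$, by Lemma \ref{LocalLemma} {\bf (d)}. Thus $n_w(y_j)>n_w(x)$ for some $j=r\log d/\log e+O(1)$, which can be chosen independently of $x$. So some $\tau_x\in I_w$ fixes $x$ and moves $y_j$. The level of $y_j$ is
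\[
n(r)=\frac{\log d}{\log e}\,r^2+O(r).
\]

\medskip

{\bf Step 2:} We determine where else $\tau_x$ can act. Let $B_x$ be the set of $i\in\{0,\dots,k-1\}$ for which $x_i$ has a preimage $y\neq x_{i+1}$ with $\bar y\in P_v$. We claim that $|B_x|\leq4d-4$.

If $\bar y=\bar x_{i+1}$, then $\bar x_{i+1}$ is critical, and this happens for at most $2d-2$ values of $i$. If $\bar y\neq\bar x_{i+1}$, then $\bar y$ is not periodic, because $\bar x_{i+1}$ is the only periodic preimage of $\bar x_i$. Each critical orbit contains at most one non-periodic point with periodic image, and $\bar y$ determines $i$. This accounts for at most $2d-2$ further values, proving the claim.

Let $x'\in T_k$ be another vertex, and suppose that the last vertex common to the paths to $x$ and $x'$ is $x_i$, with $i\notin B_x$. The next vertex on the path to $x'$ has reduction outside $P_v$. As $\tau_x$ fixes $x_i$, Lemma \ref{LocalLemma} {\bf (c)} shows that $\tau_x$ fixes $x'$ and every vertex below it.

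\medskip

{\bf Step 3:} We select many independent elements. Label the $d$ preimages of each vertex by $1,\dots,d$. To $x\in X$ attach the set $B_x$, together with the labels of the vertices $x_{i+1}$ for $i\in B_x$. There are at most $(dr)^{4d-4}$ possibilities for these data. So they are constant on a subset $X'\subseteq X$ with
\[
|X'|\gg d^r/r^{4d-4}.
\]
The paths to two distinct vertices of $X'$ cannot separate at a level in the common set $B_x$, since their next labels would agree. By Step 2, for $x\in X'$ the element $\tau_x$ acts trivially below every other vertex of $X'$. By Step 1, it acts nontrivially on the part of $T_{n(r)}$ below $x$. Products of the $\tau_x$ over distinct subsets of $X'$ therefore act differently on $T_{n(r)}$, and
\[
[K_{n(r)}:K]\geq2^{|X'|}.
\]

Given a large $n$, let $r$ be the largest prime with $n(r)\leq n$. By the prime number theorem, $r\sim\sqrt{n\log e/\log d}$. Hence
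\[
\log\log[K_n:K]\geq r\log d-O(\log r)=(1+o(1))\sqrt{n\log d\log e}.\qedhere
\]
\end{proof}

\begin{rem}
The square root is lost in Step 1. The reduced cycle has length $r$, and we go around it on the order of $r$ times, because we know no bound for the valuation $\lambda_w(f^r(c),c)$ that is essentially better than $d^r$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{GrowthThm} (ii)]
Let $r$ be a large prime, larger than the period of any periodic critical point. Let $X$ now be the set of fixed points of $f^r$ which have the same reduction as $c$ at some place not above $S$. These points have exact period $r$, and they are simple fixed points by Lemma \ref{AttractingLemma} {\bf (a)}. By (\ref{FixedPointSum}),
\[
h^S(f^r(c),c)=\sum_{\xi\in X}h^S(c,\xi).
\]
As before, (\ref{HeightBound}) and (\ref{SilvermanBound}) give $|X|\gg d^r$.

Fix $\xi\in X$ and a corresponding place $w$. Let $\tau\in I_w$ map to a topological generator of the tame quotient. Put
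\[
M_1=\mathrm{lcm}(1,2,\dots,d^r+1),\qquad M_2=(2^{2d-2})!,\qquad\sigma_\xi=\tau^{M_1M_2}.
\]

First we show that $\sigma_\xi$ acts trivially on the backward orbits of most points of $X$. Let $\xi'\in X$, and suppose that the cycle of its reduction at $w$ contains no critical point. Since $f^r$ has at most $d^r+1$ fixed points, $\tau^{M_1}$ fixes $\xi'$. An orbit of $\bar f$ which ends in that cycle meets no critical point twice. By Lemma \ref{LocalLemma} {\bf (d)}, every orbit of $\tau^{M_1}$ in the backward orbit of $\xi'$ has size at most $2^{2d-2}$. So $\sigma_\xi$ acts trivially there. By Lemma \ref{AttractingLemma} {\bf (a)}, this applies to all but at most $(2d-2)r$ points $\xi'\in X$.

Next we show that $\sigma_\xi$ moves a point in the backward orbit of $\xi$. The map $f^r$ is unramified at $\xi$, by the choice of $r$, whereas $\bar f^r$ is ramified at $\bar c$. So there is a point $y\neq\xi$ with $f^r(y)=\xi$ and $\bar y=\bar c$. Both points are preperiodic, and $[K(y,\xi):K]\ll d^{2r}$. Hence $\lambda_w(y,\xi)\ll d^{2r}$ by (\ref{Liouville}). Lemma \ref{AttractingLemma} {\bf (b)} gives points $y_j\in f^{-rj}(y)$ with
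\[
n_w(y_j)\gg2^jd^{-2r}.
\]
By Lemma \ref{LocalLemma} {\bf (e)}, the element $\tau$ acts on the $I_w$-orbit of $y_j$ as a single cycle, and $n_w(y_j)$ has only prime factors $\leq d$. If $\sigma_\xi$ fixes $y_j$, then $n_w(y_j)$ divides $M_1M_2$, and so
\[
n_w(y_j)\leq M_2(d^r+1)^d.
\]
This fails for some $j=(d+2)r\log_2d+O(1)$. The forward orbit of $y_j$ has at most $r(j+2)$ elements. Thus $\sigma_\xi$ moves a point in the backward orbit of $\xi$ which is one of the generators of $L_{n(r)}$, where now
\[
n(r)=(d+2)r^2\log_2d+O(r).
\]

Form a graph on $X$ by joining distinct points $\xi$ and $\xi'$ if $\sigma_\xi$ acts nontrivially on the backward orbit of $\xi'$, or conversely. It has at most $(2d-2)r|X|$ edges. By Tur\'an's theorem it has an independent set $X'$ with $|X'|\geq|X|/(4dr)\gg d^r/r$. Products of the $\sigma_\xi$ over distinct subsets of $X'$ have distinct restrictions to $L_{n(r)}$, so $[L_{n(r)}:K]\geq2^{|X'|}$. Choosing $r$ in terms of $n$ as in part (i) proves the result for any
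\[
\kappa<\sqrt{\frac{\log2\cdot\log d}{d+2}}.\qedhere
\]
\end{proof}

\end{document}
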